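# Transfer operators and the injectivity of proper holomorphic self-maps

Claude

*Autonomous unpublished manuscript*

## Introduction

A proper holomorphic self-map of the disc can have any degree. By a theorem of Alexander [Al], a proper holomorphic self-map of the ball of $\mathbb C^n$, $n\ge2$, has degree one. Pinchuk [Pi] found the same rigidity for maps of strictly pseudoconvex domains that are smooth up to the boundary. This suggests the following problem.

**Question.** *Let $\Omega\Subset\mathbb C^n$, $n\ge2$, be a pseudoconvex domain with smooth boundary. Is every proper holomorphic map $f:\Omega\to\Omega$ an automorphism?*

The answer is positive when the boundary is real analytic (Bedford–Bell [BB]) or when its weakly pseudoconvex part is very small (Diederich–Fornæss [DF3]). Most other results require symmetries. Berteloot [Ber] treated complete Reinhardt domains, and Coupet, Pan and Sukhov [CPS] treated circular and Hartogs domains of finite type in $\mathbb C^2$.

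Opshtein [Op1] brought in the dynamics of $f$ and settled the case of $LB$-regular complete circular domains of $\mathbb C^2$ with smooth gauge. He also showed that, if $\Omega$ has a plurisubharmonic (psh) defining function, the limit retract of a recurrent proper self-map has dimension at least two. This forces injectivity when $n=2$. In [Op2] he dealt with orbits accumulating at a strictly pseudoconvex point. Building on [Op1], Janardhanan [Ja] treated balanced domains of finite type in $\mathbb C^n$. For quasi-balanced domains in $\mathbb C^3$, see Haridas–Janardhanan [HJ2]. The case of general domains of finite type is listed as open in the survey [PSS].

We answer the Question for large classes of domains, in every dimension and without any symmetry. Our first result settles the recurrent case completely. Recall that $f$ is *recurrent* if its iterates are not compactly divergent.

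**Theorem 1.** *Let $\Omega\Subset\mathbb C^n$, $n\ge2$, be a pseudoconvex domain with smooth boundary. Every recurrent proper holomorphic self-map of $\Omega$ is an automorphism.*

For arbitrary dynamics we use the Diederich–Fornæss index [DF1]. It is the supremum of the $\eta\in(0,1)$ such that $-r^\eta$ is psh in $\Omega$ near $b\Omega$ for some smooth defining function $r$, taken positive in $\Omega$.

**Theorem 2.** *Let $\Omega\Subset\mathbb C^n$, $n\ge2$, be a pseudoconvex domain with smooth boundary and Diederich–Fornæss index one. Every proper holomorphic self-map of $\Omega$ that is smooth on $\overline\Omega$ is an automorphism.*

Both the index condition and the smoothness of the map are automatic in the classical situations.

**Theorem 3.** *Let $\Omega\Subset\mathbb C^n$, $n\ge2$, be a pseudoconvex domain with smooth boundary. Every proper holomorphic self-map of $\Omega$ is an automorphism in each of the following cases:*

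1. *$\Omega$ is of finite D'Angelo type or, more generally, $B$-regular;*
2. *$\Omega$ is convex, or quasi-balanced, or more generally has a defining function (negative in $\Omega$) that is psh at the points of $b\Omega$;*
3. *$n=2$ and $\Omega$ has Diederich–Fornæss index one.*

In particular, the injectivity theorem of [Op1] holds in all dimensions, and either one of its two hypotheses, $LB$-regularity or complete circularity, suffices. We do not settle the Question in full. What remains is the case of a non-recurrent map when the index is less than one or the map is not smooth up to the boundary.

The idea for Theorem 2 is that a map of degree $d\ge2$ creates a symmetry of the domain. We push the normal vector field forward by $f^k$, summing over all preimages. After normalization this yields a nonzero holomorphic vector field $X$ such that $iX$ is tangent to the boundary. The rigidity of strictly pseudoconvex CR structures then forces $f'X=\kappa\,X\circ f$ for some $\kappa>1$. The flow of $X$ carries half of the points of a typical fibre of $f^k$ into a single fibre, at a distance from the boundary that decays at an arbitrarily small exponential rate. A lower bound for the Jacobian of $f^k$, which also gives Theorem 1, shows that no fibre has that many points there.

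Section 1 collects preliminaries. Section 2 contains the Jacobian bound and the proof of Theorem 1. The field $X$ is constructed in Section 3, and its equivariance is proved in Section 4. Section 5 proves Theorems 2 and 3. The appendix establishes an averaged Hopf lemma.

**Notation.**

- "Smooth" means $C^\infty$. Throughout, $\Omega\Subset\mathbb C^n$ is a pseudoconvex domain with smooth boundary and $n\ge2$.
- $S$ is the set of strictly pseudoconvex points of $b\Omega$.
- Defining functions are positive in $\Omega$. We fix one, $\delta$, with $\delta\le1$.
- For a function $r$, we write $\partial r(v)=\sum r_{z_j}v_j$ and $r_{v\bar w}=\sum r_{z_i\bar z_j}v_i\bar w_j$. We put $\ell=\partial\delta/\delta$.
- Vector fields are maps with values in $\mathbb C^n$. We fix a smooth field $N$ on $\overline\Omega$ such that $\chi:=\partial\delta(N)$ is nonnegative and equals $1$ near $b\Omega$.
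- $JF=\det F'$, and $\lambda_F=(\delta\circ F)/\delta$.

## 1. Preliminaries

### 1.1. Hopf lemmas

Every positive superharmonic function $s$ on $\Omega$ satisfies
$$s(z)\ge c\,\delta(z)\int_\Omega s, \tag{1}$$
where $c>0$ depends only on $\Omega$. Indeed, $s$ is an increasing limit of Green potentials. The Green function satisfies $G(z,w)\ge c\,\delta(z)\delta(w)$ (see [BrC, Lemma 3.2]) and $\int_\Omega G(z,w)\,dz\le C\delta(w)$.

Pseudoconvexity enters through the next inequality.

**Lemma 1.1.** *Let $b=-\log\delta$. There are a smooth $(1,0)$-form $\alpha$ on $\overline\Omega$ and a constant $C$ such that*
$$b_{v\bar v}\ge|\partial b(v)+\alpha(v)|^2-C|v|^2\quad\text{on }\Omega .$$

*Proof.* It suffices to work near $b\Omega$. Write $v=w+\partial\delta(v)N$, so that $\partial\delta(w)=0$, and put $\alpha(v)=\delta_{w\bar N}+\frac12\partial\delta(v)\,\delta_{N\bar N}$. Then
$$b_{v\bar v}=|\partial b(v)|^2+2\operatorname{Re}\big(\overline{\partial b(v)}\,\alpha(v)\big)-\delta_{w\bar w}/\delta .$$
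By pseudoconvexity and smoothness, $-\delta_{w\bar w}\ge-C\delta|w|^2$. Completing the square gives the result. ∎

The following consequence will replace a psh defining function. It is proved in the appendix.

**Lemma 1.2.** *There is a constant $C$ such that, for every holomorphic map $\varphi:\mathbb D\to\Omega$ and every $0<t\le1$,*
$$\int_0^{2\pi}\log\delta\big(\varphi(e^{-t+i\vartheta})\big)\frac{d\vartheta}{2\pi}\ \ge\ \log t+\int_0^{2\pi}\log\delta\big(\varphi(e^{-1+i\vartheta})\big)\frac{d\vartheta}{2\pi}-C .$$

### 1.2. Proper maps at the boundary

A proper holomorphic map $F:\Omega\to\Omega$ is a finite branched covering. By a theorem of Bell [Be], it extends smoothly to $\Omega\cup S$.

If $F$ is smooth near $x\in b\Omega$, then $\lambda_F$ is smooth and positive near $x$. We recall the argument, due to Fornæss [Fo]. By Lemma 1.1, for $M$ large the function $-(\delta e^{-M|z-F(x)|^2})^{2/3}$ is psh in $\Omega$ near $F(x)$. The classical Hopf lemma gives $\delta\circ F\ge c\,\delta^{3/2}$ on the inner normal at $x$. Hence the normal derivative of $\delta\circ F$ at $x$ is not zero.

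Let $\Lambda\ge0$ be the Levi determinant of $\delta$ on $b\Omega$, so that $S=\{\Lambda>0\}$. Computing the Levi determinant of $\delta\circ F=\lambda_F\delta$ in two ways gives the classical identity
$$|JF|^2\,\Lambda\circ F=\lambda_F^{\,n+1}\Lambda\quad\text{on }S. \tag{2}$$
In particular $F(S)\subset S$, and $JF$ does not vanish on $S$.

### 1.3. Cauchy estimates

For $x\in\Omega$ and $v\in\mathbb C^n$, put
$$\|v\|_x=|\ell_x(v)|+\delta(x)^{-1/2}|v| .$$
By Taylor's formula there is $c>0$ such that the disc $\{x+\zeta v:|\zeta|<c/\|v\|_x\}$ lies in $\{\delta>\delta(x)/2\}$. So every holomorphic map $F:\Omega\to\Omega$ satisfies
$$|F'(x)v|\le C\|v\|_x, \tag{3}$$
with $C$ independent of $F$.

## 2. The Jacobian of a proper self-map

This section bounds the Jacobian of a proper self-map from below, independently of its degree, and draws two consequences. Passing from the boundary to the interior through the maximum principle is an idea that goes back to the strictly pseudoconvex case [Pi].

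### 2.1. A lower bound

**Proposition 2.1.** *There are a point $z_0\in\Omega$, a compact set $K\subset\Omega$ and $c>0$ such that every proper holomorphic map $F:\Omega\to\Omega$ satisfies*
$$|JF(z_0)|^2\ge c\,\min_K(\delta\circ F)^{n+1}.$$

*Proof.* Let $p\in b\Omega$ be a point farthest from the origin. For small $\epsilon$, the cap
$$U=\overline\Omega\cap\{\operatorname{Re}\langle z,p\rangle>|p|^2-\epsilon\}$$
is convex and $U\cap b\Omega\Subset S$. By (2),
$$|JF|^2\ge c\,\lambda_F^{\,n+1}>0\quad\text{on }U\cap b\Omega, \tag{4}$$
with $c$ independent of $F$.

The function $JF$ has no zero in $U$. Indeed, its zero set in $\Omega$, if not empty, has pure dimension $n-1\ge1$. The maximum of $\operatorname{Re}\langle z,p\rangle$ on the closure of that set is therefore attained at a point of $b\Omega$. If the set met $U$, this point would lie in $U\cap b\Omega$, contrary to (4).

Take a complex line orthogonal to $p$ through $(1-s)p$, with $s>0$ small. It meets $\overline\Omega$ in a smoothly bounded convex set contained in $U$. Let $\psi:\overline{\mathbb D}\to U$ be a conformal parametrization of this set. Put $z_0=\psi(0)$ and $K=\psi(\{|\zeta|=e^{-1}\})$.

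Apply Lemma 1.2 to $F\circ\psi$, use $\delta(\psi(e^{-t+i\vartheta}))\le Ct$, and let $t\to0$. We obtain
$$\int_0^{2\pi}\log\lambda_F(\psi(e^{i\vartheta}))\,\frac{d\vartheta}{2\pi}\ge\min_K\log(\delta\circ F)-C .$$
Since $\log|JF\circ\psi|$ is harmonic, the result follows from (4) and the mean value property. ∎

### 2.2. Proof of Theorem 1

The domain $\Omega$ is taut. As $f$ is recurrent, a subsequence of its iterates converges to a holomorphic retraction $\rho$ of $\Omega$ onto a closed submanifold $M$, and $f|_M$ is an automorphism of $M$ [Ab, Theorem 2.1.29]. Proposition 2.1, applied along this subsequence, gives $J\rho(z_0)\ne0$. Hence $\dim M=n$, so $M=\Omega$. ∎

### 2.3. Counting preimages away from the boundary

**Proposition 2.2.** *Let $f:\Omega\to\Omega$ be proper, holomorphic and smooth on $\overline\Omega$. There are constants $C,D$ with the following property. For all $k\ge1$ and $0<t<1/2$, there is a measurable set $E\subset\Omega$ of volume at most $Ce^{-k^2}$ such that each fibre of $f^k$ has at most $C(k/t)^D$ points in $\{\delta\ge t\}\setminus E$.*

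*Proof.* Write $F=f^k$. Since $\lambda_f>0$ on $\overline\Omega$, Proposition 2.1 gives $|JF(z_0)|\ge e^{-Ck}$. For a suitable $C_0$, the function $s=C_0k-\log|JF|$ is positive, and $-s$ is psh. By (1), $\int_\Omega s\le Ck$.

Cover $\{\delta\ge t\}$ by $O(t^{-2n})$ balls $B_i$ of radius $ct$ whose concentric enlargements $8B_i$ lie in $\Omega$. Each $B_i$ contains a point $z_i$ with
$$s(z_i)\le L:=C_1kt^{-2n},$$
where $C_1$ is a large constant.

We use [Hö1, Theorem 4.4.5]: psh functions $\psi<1$ on the unit ball with $\psi(0)=0$ satisfy a uniform bound $\int_{|z|<1/2}e^{-\psi}\le C$. Applied to $(s(z_i)-s)/L$ on $B(z_i,4ct)$, this gives $\int_{B_i}e^{s/L}\le Ct^{2n}$. Put $M=k^2L$ and $E=\{\delta\ge t,\ s>M\}$. Then $\operatorname{vol}E\le Ce^{-k^2}$.

Let $z\in B_i\cap\{\delta\ge t\}\setminus E$, so that $|JF(z)|\ge e^{-M}$. The first two derivatives of $F$ on $2B_i$ have norm at most $Ct^{-2}\le e^M$. The least singular value of $F'(z)$ is therefore at least $e^{-nM}$, and
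$$|F(z+h)-F(z)|\ge\tfrac12e^{-nM}|h|\qquad\text{for }|h|\le\varrho:=e^{-(n+2)M}.$$
Hence the balls $B(z,\varrho/3)\subset2B_i$, centred at those points $z$ that lie in a given fibre $F^{-1}(w)$, are disjoint. On their boundaries $|F-w|\ge e^{-nM}\varrho/6$.

The Taylor polynomial $P$ of $F$ of degree $m$ at the centre of $B_i$ satisfies $|F-P|\le C2^{-m}$ on $2B_i$. For some $m=O(M)$, Rouché's theorem shows that $P-w$ has a zero in each of these balls and none on their boundaries. Such zeros are isolated, because compact analytic subsets of a ball are finite. By Bézout's theorem there are at most $m^n$ of them. Summing over $i$ gives the bound $Ct^{-2n}M^n$. ∎

## 3. Construction of a holomorphic vector field

From now on, until the end of Section 5.2, $\Omega$ has index one and $f$ is a proper holomorphic self-map, smooth on $\overline\Omega$, of degree $d\ge2$. We write $\lambda=\lambda_f$. The aim of this section is to build a holomorphic vector field fixed by a transfer operator.

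Call a defining function $r$ *$\eta$-admissible* if $-r^\eta$ is psh on all of $\Omega$. Such functions exist for every $\eta<1$. To pass from a neighbourhood of the boundary to all of $\Omega$, compose $-r^\eta$ with a convex nondecreasing function that is the identity near $0$ and is constant below a small negative level.

### 3.1. The transfer operator

For a function $\phi$ and a vector field $Z$, set
$$f_*\phi(y)=\sum_{f(x)=y}\phi(x),\qquad f_*Z(y)=\sum_{f(x)=y}f'(x)Z(x),$$
counting multiplicities. These operators preserve continuity, and the first preserves plurisubharmonicity. Its action on psh functions is a basic tool of Dinh and Sibony [DS].

Fix a ball $B\Subset\Omega$ and put
$$\theta=\limsup_{k\to\infty}\Big(\int_Bf^k_*(1/\delta)\Big)^{1/k},\qquad\kappa=\theta/d,\qquad\mathcal L=\theta^{-1}f_* .$$
The number $\theta$ is finite because $\lambda$ is bounded. It does not change if $\delta$ is replaced by another defining function.

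**Lemma 3.1.**

1. *We have $\kappa>1$.*
2. *If $r$ is $\eta$-admissible with $\frac12\le\eta<1$, then*
$$f^k_*(1/r)\le C\,\delta^{-1/\eta}\int_Bf^k_*(1/r),$$
*with $C$ independent of $r$, $\eta$ and $k$.*
3. *For $0\le\beta<1$ and $\epsilon>0$, we have $\mathcal L^k(\delta^{-\beta})\le C_{\beta,\epsilon}\,\kappa^{-(1-\beta)k/2}\,\delta^{-\beta-\epsilon}$.*

*Proof.* (1) We have $\int_{f^{-k}(B)}|Jf^k|^2=d^k\operatorname{vol}B$, and $|Jf^k|^2\le C\delta^{-2n}$ by Cauchy's estimates. So at least half of this integral comes from $\{\delta<C'd^{-k/(2n)}\}$. Therefore
$$\int_Bf^k_*(1/\delta)=\int_{f^{-k}(B)}\frac{|Jf^k|^2}{\delta}\ge c\,d^{\,k+k/(2n)} .$$

(2) The function $(t_i)\mapsto(\sum t_i^{-1/\eta})^{-\eta}$ is concave and increasing on the positive orthant. Apply it to the superharmonic functions $r^\eta\circ g$, where $g$ runs over the local inverse branches of $f^k$. It follows that $s=(f^k_*(1/r))^{-\eta}$ is superharmonic off the critical values of $f^k$. Being continuous, it is superharmonic on $\Omega$. Jensen's inequality gives $\int_Bs\ge c\,(\int_Bf^k_*(1/r))^{-\eta}$, and we conclude by (1).

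(3) By Hölder's inequality, $\mathcal L^k(\delta^{-\beta})\le\kappa^{-(1-\beta)k}\,(\mathcal L^k(1/\delta))^\beta$. The second assertion, with $1/\eta\le1+\epsilon$, gives $\mathcal L^k(1/\delta)\le Ce^{o(k)}\delta^{-1-\epsilon}$. ∎

### 3.2. Decay of almost tangential fields

**Lemma 3.2.** *There are constants $0<\epsilon_0<a<\frac12$, $0<q<1$ and $C$ such that every vector field $R$ with $|R|+|\ell(R)|\le\delta^{-\epsilon_0}$ satisfies*
$$|\mathcal L^kR|+|\ell(\mathcal L^kR)|\le Cq^k\delta^{-a}\qquad(k\ge0).$$

*Proof.* Suppose $\epsilon_0\le\frac14$. Since $\|R\|\le\delta^{-1/2-\epsilon_0}$, estimate (3) and Lemma 3.1 give
$$|\mathcal L^kR|\le C\kappa^{-k/8}\delta^{-1/2-2\epsilon_0}.$$
Since $f'$ and $\lambda$ are bounded, we also have $|\mathcal L^kR|\le A_0^k\delta^{-\epsilon_0}$, with $A_0$ independent of $\epsilon_0$.

Choose $s\in(0,1)$ such that $q_1:=A_0^s\kappa^{-(1-s)/8}<1$, and set $\epsilon_0=s/8$. The weighted geometric mean of the two bounds gives
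$$|\mathcal L^kR|\le Cq_1^k\delta^{-a_1},\qquad a_1=\tfrac12-\tfrac s4 .$$

Differentiating $\delta\circ f=\lambda\delta$ gives $\ell(f'v)=\ell(v)+\partial\log\lambda(v)$. Hence $|\ell(\mathcal LZ)|\le\mathcal L(|\ell(Z)|+C|Z|)$ for every field $Z$. Fix $a\in(a_1,\frac12)$. Iterating and using Lemma 3.1 again, we get
$$|\ell(\mathcal L^kR)|\le\mathcal L^k|\ell(R)|+C\sum_{j<k}\mathcal L^{k-j}|\mathcal L^jR|\le C\delta^{-a}\sum_{j\le k}q_1^j\kappa^{-(k-j)/4}.$$
Any $q$ with $\max(q_1,\kappa^{-1/4})<q<1$ is suitable. ∎

The constants $\epsilon_0$, $a$, $q$ are now fixed.

### 3.3. Images of the normal field

Let $r$ be $\eta$-admissible, with $1/(1+\epsilon_0)\le\eta<1$. Put
$$Z=\frac\delta rN,\qquad Z_k=\mathcal L^kZ,\qquad\gamma_k=\mathcal L^k(1/r),\qquad\mu_k=\int_B\gamma_k .$$
In the rest of Section 3, a constant depends on $r$ or $\eta$ only if it carries the subscript $r$. By Lemma 3.1 and (3),
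$$\gamma_k\le C\mu_k\delta^{-1-\epsilon_0},\qquad|Z_k|\le C\gamma_k,\qquad\limsup\mu_k^{1/k}=1. \tag{5}$$

We first show that $Z_k$ is close to a positive multiple of $N$.

**Lemma 3.3.** *The fields $T_k=Z_k-\delta\gamma_kN$ satisfy*
$$|T_k|+|\ell(T_k)|\le C\delta^{-a}\sum_{j\le k}q^{k-j}\mu_j .$$

*Proof.* We have $T_0=0$ and $T_k=\mathcal LT_{k-1}+R_k$, where
$$R_k(y)=\theta^{-1}\sum_{f(x)=y}\delta(x)\gamma_{k-1}(x)W(x),\qquad W=f'N-\lambda\,N\circ f .$$
The map $W$ is bounded, and
$$\partial\delta_{f(x)}(W(x))=\big[\delta\,\partial\lambda(N)+\lambda(\chi-\chi\circ f)\big](x)=O(\delta(x)).$$
Since $\delta(x)$ and $\delta(f(x))$ are comparable, it follows that
$$|R_k|+|\ell(R_k)|\le C\delta\gamma_k\le C\mu_k\delta^{-\epsilon_0}.$$
Now apply Lemma 3.2 to each term of $T_k=\sum_{j=1}^k\mathcal L^{k-j}R_j$. ∎

Next we show that $Z_k$ is almost holomorphic. The gain of a small power of $1-\eta$ in the derivatives of a normal field is familiar from the $\bar\partial$-Neumann problem [Ko, LS].

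**Lemma 3.4.** *For every compact set $K\subset\Omega$,*
$$\int_K|\bar\partial Z_k|\le C_K\sqrt{1-\eta}\;\mu_k+C_{K,r}\,(\mu_k\kappa^{-k})^{1/2}.$$

*Proof.* Admissibility says that the Hermitian form
$$Q(v,w)=(1-\eta)\,\partial r(v)\overline{\partial r(w)}-r\,r_{v\bar w}$$
is nonnegative. The complex Hessian of $1/r$ is
$$H(v)=r^{-3}\big(Q(v,v)+(1+\eta)|\partial r(v)|^2\big).$$
Thus $Q(v,v)$ and $|\partial r(v)|^2$ are both at most $r^3H(v)$.

We have $\partial r(Z)=1+r\phi$ with $\phi$ smooth on $\overline\Omega$. Hence $Q(Z,Z)\le1-\eta+C_rr$, and the Cauchy–Schwarz inequality for $Q$ gives
$$r\,|r_{Z\bar v}|\le\big(2\sqrt{1-\eta}+C_r\sqrt r\big)\,r^{3/2}H(v)^{1/2}.$$
Write $\bar\partial_v=\sum\bar v_j\,\partial/\partial\bar z_j$. Differentiating $\partial r(Z)=1+r\phi$ gives
$$\partial r(\bar\partial_vZ)=-r_{Z\bar v}+\phi\,\overline{\partial r(v)}+r\,\bar\partial_v\phi .$$
Moreover $|\ell(w)|\le|\partial r(w)|/r+C_r|w|$ for every $w$. Combining these estimates,
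$$\|\bar\partial_vZ\|\le2\sqrt{1-\eta}\;r^{-1/2}H(v)^{1/2}+C_r\big(H(v)^{1/2}+r^{-1/2}|v|\big). \tag{6}$$

Off the critical values of $f^k$, let $g$ run over the $d^k$ local inverse branches, and put $v_{g,i}=\partial g/\partial y_i$. Since $(f^k)'$ and $g$ are holomorphic, (3) gives
$$|\bar\partial f^k_*Z|\le C\sum_{g,i}\|\bar\partial_{v_{g,i}}Z\|_{g}.$$
We also have
$$\sum_{g,i}H(v_{g,i})=\tfrac14\Delta f^k_*(1/r),\qquad\sum_{g,i}|v_{g,i}|^2=\tfrac14\Delta f^k_*(|z|^2).$$
The mass on $K$ of the Laplacian of a nonnegative subharmonic function is controlled by its supremum on a compact neighbourhood of $K$. By (5), therefore,
$$\int_K\sum_g\frac1{r\circ g}+\int_K\sum_{g,i}H(v_{g,i})\le C_K\theta^k\mu_k,\qquad\int_K\sum_{g,i}\big(1+|v_{g,i}|^2\big)\le C_Kd^k .$$
Sum (6) over $g$ and $i$, integrate over $K$, apply Cauchy–Schwarz and divide by $\theta^k$. This proves the estimate for the pointwise derivative.

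Finally, $Z_k$ is locally bounded and the critical values form a proper analytic subset. So the pointwise derivative is also the distributional one. ∎

### 3.4. Passage to the limit

**Proposition 3.5.** *There is a holomorphic vector field $X\not\equiv0$ on $\Omega$ with $f_*X=\theta X$ such that, for $u=\partial\delta(X)$,*
$$|X|\le C\delta^{-a},\qquad|\operatorname{Im}u|\le C\delta^{1-a},\qquad\operatorname{Re}u\ge-C\delta^{1-a}. \tag{7}$$

*Proof.* We average the $Z_k$ with slowly varying weights, in the spirit of Patterson's construction of conformal measures.

Fix $r$ as above, and $0<\epsilon<1$ with $e^{2\epsilon}<\min(\kappa,1/q)$. By (5), there is $k_0$ with $\mu_{k_0}e^{\epsilon k_0}\ge1/\epsilon$. Let $p_k$ be proportional to $e^{-\epsilon|k-k_0|}$ and normalized by $\sum p_k\mu_k=1$. Then
$$e^{-\epsilon}\le p_{k+1}/p_k\le e^\epsilon,\qquad p_0\le\epsilon,\qquad\sum p_k\kappa^{-k}\le C\epsilon .$$
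Put $\gamma=\sum p_k\gamma_k$, $Y=\sum p_kZ_k$ and $T=Y-\delta\gamma N$. By (5) and Lemma 3.3,
$$\int_B\gamma=1,\qquad0\le\gamma\le C\delta^{-1-\epsilon_0},\qquad|T|+|\ell(T)|\le C\delta^{-a}, \tag{8}$$
with $C$ independent of $r$ and $\epsilon$. The properties of the weights and Lemma 3.4 give
$$|\mathcal L\gamma-\gamma|+|\mathcal LY-Y|\le C\epsilon\,(\gamma+1/r),\qquad\int_K|\bar\partial Y|\le C_K\sqrt{1-\eta}+C_{K,r}\sqrt\epsilon .$$

Take weak-$*$ limits in $L^\infty_{\rm loc}(\Omega)$ along subsequences, first as $\epsilon\to0$ and then as $\eta\to1$. The operator $f_*$ is weak-$*$ continuous, by the change of variables formula and the properness of $f$. We obtain a function $\gamma$ and a field $X$ such that (8) holds almost everywhere with $T=X-\delta\gamma N$, and
$$\mathcal L\gamma=\gamma,\qquad\mathcal LX=X,\qquad\bar\partial X=0 .$$
Since $u=\delta\gamma\chi+\delta\,\ell(T)$, the estimates (7) follow from (8).

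Suppose $X\equiv0$. Then $\gamma\chi=-\ell(T)$, so $\gamma\le C\delta^{-a}$ on $\Omega$. By Lemma 3.1, $\gamma=\mathcal L^k\gamma$ tends to $0$ uniformly on $B$. This contradicts $\int_B\gamma=1$. ∎

## 4. Equivariance of the vector field

The relation $f_*X=\theta X$ concerns a sum over $d$ preimages. We show here that all terms of this sum are equal. Pull-backs of tangent holomorphic vector fields were used by Berteloot [Ber] on Reinhardt domains, where such fields are supplied by the torus action.

**Lemma 4.1.** *The field $X$ extends smoothly to $\Omega\cup S$, and $iX$ is tangent to $S$.*

*Proof.* The components of $X$ are holomorphic and of polynomial growth. They are therefore the Poisson integrals of their distributional boundary values $X_j^b$.

Let $\nu$ be the outer unit normal, let $V$ denote differentiation along the tangent field $i\nu$, and let $\mathcal N$ be the Dirichlet-to-Neumann operator. The Cauchy–Riemann equation in the normal direction reads
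$$(\mathcal N+iV)X_j^b=0 .$$
This pseudodifferential operator has principal symbol $|\xi|-\xi(i\nu)$, whose zeros form a bundle of half-lines $\Sigma\subset T^*b\Omega\setminus0$. By microlocal elliptic regularity [Hö2, §18.1], the wave front set of $X_j^b$ lies in $\Sigma$. The same then holds for $u^b=\sum\delta_{z_j}X_j^b$.

By (7), the distribution $u^b$ is real, so its wave front set is invariant under $\xi\mapsto-\xi$. Since $\Sigma\cap(-\Sigma)=\emptyset$, the function $u^b$ is smooth.

Let $L_1,\dots,L_{n-1}$ be a local frame of $T^{1,0}b\Omega$. As the $X_j^b$ are CR,
$$\partial\delta(X^b)=u^b,\qquad\delta_{X^b\bar L_m}=\bar L_mu^b\quad(1\le m<n).$$
On $S$ this linear system for $X^b$ has a smooth invertible matrix. Thus $X^b$ is smooth on $S$, and its Poisson integral $X$ is smooth up to $S$. Finally, $d\delta(iX)=-2\operatorname{Im}u=0$ on $S$. ∎

**Proposition 4.2.** *We have $f'X=\kappa\,X\circ f$ on $\Omega$.*

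*Proof.* For a meromorphic vector field $Y$ on $\Omega$, put $f^*Y=(f')^{-1}\,Y\circ f$. Let $\mathfrak m$ be the real vector space spanned by the fields $(f^*)^kX$, $k\ge0$.

By (2), $f$ maps $S$ into $S$ and $Jf\ne0$ on $S$. By Lemma 4.1, each $Y\in\mathfrak m$ is therefore holomorphic in $\Omega$ near $S$ and smooth up to $S$, with $iY$ tangent to $S$. In other words, $iY|_S$ is an infinitesimal CR automorphism.

Fix a connected component $S_0$ of $S$. By boundary uniqueness, $Y\mapsto iY|_{S_0}$ is injective. By the theory of Cartan, Tanaka and Chern–Moser [CM], the infinitesimal CR automorphisms of a connected smooth strictly pseudoconvex hypersurface of $\mathbb C^n$, $n\ge2$, form a space of dimension at most $n(n+2)$. Hence $\mathfrak m$ has finite dimension.

The linear map $f^*:\mathfrak m\to\mathfrak m$ is injective, so it is surjective. Thus $f'X=Y\circ f$ for some $Y\in\mathfrak m$. Summing over a generic fibre gives $\theta X=f_*X=d\cdot Y$, that is, $Y=\kappa X$. ∎

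## 5. Injectivity

We now use the flow of $X$ to move fibres of $f^k$ away from the boundary, and compare the outcome with Proposition 2.2.

### 5.1. The flow of $X$

Let $\Phi_s$ be the local flow of $\dot z=X(z)$ in $\Omega$, for real time $s\ge0$. Each $\Phi_s$ is holomorphic and injective on its domain.

**Lemma 5.1.** *There is $A>0$ with the following property. For all small $\sigma>0$ and $\tau=\sigma^A$, the map $\Phi_\tau$ is defined on $G_\sigma=\{|u|>2\sigma\}$, and there*
$$\delta\circ\Phi_\tau\ge\sigma\tau,\qquad|J\Phi_\tau|\ge\tfrac12 .$$

*Proof.* We first establish
$$|\nabla u|\le C\delta^{-a},\qquad|\operatorname{tr}X'|\le C\delta^{-a-1/2}. \tag{9}$$
Fix $x$ near $b\Omega$. On the ball $B(x,c\delta(x))$, the holomorphic function $h(z)=\partial\delta_x(X(z))$ differs from $u$ by $O(\delta(x)^{1-a})$. By (7), $|\operatorname{Im}h|\le C\delta(x)^{1-a}$ on this ball. Hence $|h'(x)|\le C\delta(x)^{-a}$, which gives the first estimate.

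For the second, compute the trace in an orthonormal basis whose last $n-1$ vectors span $\ker\partial\delta_x$. The first diagonal entry is $O(|h'(x)|)$. The others are $O(\delta(x)^{-a-1/2})$, by Cauchy's estimate on the discs of Section 1.3. This proves (9). Since $a<\frac12$, it follows that $u$ is Hölder continuous of exponent $\frac12$ on $\Omega$.

Choose $A\ge6$ with $A(\frac12-a)>1$, and let $x\in G_\sigma$. We claim that the trajectory of $x$ exists for $0\le s\le\tau$ and satisfies $\delta(\Phi_s(x))\ge\sigma s$.

Suppose first that $\delta(x)\le\sigma^3$. Then (7) gives $\operatorname{Re}u(x)>\sigma$. Along the flow, $\frac d{ds}\delta=2\operatorname{Re}u$. As long as $\operatorname{Re}u\ge\sigma/2$, we thus have $\delta(\Phi_s(x))\ge\delta(x)+\sigma s$. Using $|X|\le C\delta^{-1/2}$, we get
$$|\Phi_s(x)-x|\le C(s/\sigma)^{1/2},\qquad|u(\Phi_s(x))-u(x)|\le C(s/\sigma)^{1/4}.$$
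For $s\le\tau$, the last quantity is at most $C\sigma^{5/4}<\sigma/2$. So these inequalities persist up to time $\tau$.

Suppose now that $\delta(x)>\sigma^3$. On $\{\delta\ge\sigma^3/2\}$ the speed is at most $C\sigma^{-3/2}$, and $\tau\sigma^{-3/2}=o(\sigma^3)$. The trajectory cannot leave this set before time $\tau$. This proves the claim.

Finally, Liouville's formula and (9) give
$$\big|\log|J\Phi_\tau(x)|\big|\le C\int_0^\tau(\sigma s)^{-a-1/2}\,ds\le C\sigma^{-1}\tau^{1/2-a},$$
which tends to $0$ with $\sigma$. ∎

### 5.2. Proof of Theorem 2

Assume that $f$ has degree $d\ge2$, and let $X$ be the field constructed above. Fix a ball $B'\Subset\Omega$ on which $|X|\ge c>0$. With $D$ from Proposition 2.2 and $A$ from Lemma 5.1, choose $\epsilon>0$ such that
$$(\kappa e^\epsilon)^{a+1/2}<\kappa,\qquad2(A+1)D\epsilon<\log d. \tag{10}$$
For large $k$, put $\sigma=e^{-2\epsilon k}$, $\tau=\sigma^A$ and $t=\sigma\tau$.

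**Step 1: half of each regular fibre over $B'$ lies in $G_\sigma$.** By Lemma 3.1 and the definition of $\theta$, we have $f^k_*(1/\delta)\le\frac12\theta^ke^{\epsilon k}$ on $B'$. So if $y\in B'$ is a regular value of $f^k$, at least $d^k/2$ of its preimages $x$ satisfy
$$1/\delta(x)\le\kappa^ke^{\epsilon k}.$$
For such $x$, Proposition 4.2, (3) and (7) give
$$c\,\kappa^k\le|(f^k)'(x)X(x)|\le C\,|u(x)|\,\kappa^ke^{\epsilon k}+C(\kappa e^\epsilon)^{(a+1/2)k}.$$
By (10), the last term is $o(\kappa^k)$. Hence $|u(x)|\ge c'e^{-\epsilon k}>2\sigma$.

**Step 2: the flow sends these points into a single fibre.** For each such $x$, the curve $s\mapsto f^k(\Phi_s(x))$ solves $\dot z=\kappa^kX(z)$ with $z(0)=y$. It therefore does not depend on $x$. The points $\Phi_\tau(x)$ are thus distinct and have the same image under $f^k$. By Lemma 5.1, they lie in $\{\delta\ge t\}$.

**Step 3: counting.** Let $E$ be the set given by Proposition 2.2 for these $k$ and $t$. By Lemma 5.1, the set $G_\sigma\cap\Phi_\tau^{-1}(E)$ has volume at most $4\operatorname{vol}E$. Its image under $f^k$ has volume at most $C^ke^{-k^2}$, which is less than $\operatorname{vol}B'$ for large $k$. Choose the regular value $y\in B'$ outside this image. Then none of the points $\Phi_\tau(x)$ lies in $E$, and Proposition 2.2 gives
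$$\tfrac12d^k\le C(k/t)^D=Ck^De^{2(A+1)D\epsilon k}.$$
For large $k$ this contradicts (10). Hence $d=1$, and $f$ is an automorphism. ∎

### 5.3. Proof of Theorem 3

Recall that $\Omega$ satisfies Condition R if its Bergman projection preserves $C^\infty(\overline\Omega)$. In that case every proper holomorphic self-map is smooth on $\overline\Omega$ [BC, DF2]. By Theorem 2, it suffices to check that $\Omega$ satisfies Condition R and has index one.

1. Domains of finite type have Catlin's property (P) [Ca], which for smoothly bounded pseudoconvex domains is equivalent to $B$-regularity [Si]. Property (P) implies Condition R [Ca] and index one [Si, Ha].
2. A defining function that is psh on the boundary gives Condition R [BS] and index one [FH]. Convex domains have such a function, and so do smoothly bounded pseudoconvex quasi-balanced domains [HJ1].
3. In $\mathbb C^2$, index one implies Condition R [LS, Corollary 2]. ∎

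## Appendix. Proof of Lemma 1.2

Write $\zeta=e^{-t+i\vartheta}$ and $v=\zeta\varphi'(\zeta)$, and let $\langle\cdot\rangle$ denote the mean over $\vartheta$. With $b$ and $\alpha$ as in Lemma 1.1, put
$$\beta(t)=\langle b\circ\varphi\rangle,\qquad e(t)=\langle|v|^2\rangle,\qquad I(t)=\int_t^\infty e(s)\,ds .$$
We must show that $\beta(t)\le\beta(1)+\log(1/t)+C$.

If $\varphi=\sum c_j\zeta^j$, then
$$\int_0^\infty I=\tfrac14\sum_{j\ge1}|c_j|^2\le C,$$
because $\Omega$ is bounded. Stokes' theorem, applied to $\varphi^*\alpha$ on $\{|\zeta|<e^{-t}\}$, gives $|\langle\alpha(v)\rangle|\le CI(t)$.

We have $-\beta'=\langle2\operatorname{Re}\partial b(v)\rangle$ and $\beta''=4\langle b_{v\bar v}\rangle$. By Lemma 1.1 and the Cauchy–Schwarz inequality,
$$\beta''\ge\big(-\beta'+2\operatorname{Re}\langle\alpha(v)\rangle\big)^2-C_1e .$$
Hence $P=-\beta'+C_1I$ satisfies
$$-P'\ge\big(\max(P-C_2I,0)\big)^2 .$$

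In particular $P$ is nonincreasing. Suppose $P(t)>0$. Then $P>0$ on $(0,t]$, and there $(1/P)'\ge1-2C_2I/P$. Integrating this linear inequality and using Jensen's inequality, we obtain
$$\frac1{P(t)}\ge\int_0^t\exp\Big(-2C_2\int_s^tI\Big)ds\ge t\exp(-2C_2m(t)),\qquad m(t)=\frac1t\int_0^tsI(s)\,ds .$$
Since $m\le\int_0^\infty I\le C$, it follows that
$$-\beta'(t)\le P(t)\le\frac{1+Cm(t)}t .$$
This is also true when $P(t)\le0$. By Fubini's theorem, $\int_0^1m(t)\,dt/t\le\int_0^\infty I\le C$. Integrating from $t$ to $1$ completes the proof. ∎
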